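\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\breve{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\g}{\mathfrak g}
\newcommand{\uu}{\mathfrak u}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ls}[1]{(\!(#1^{1/p^\infty})\!)}
\newcommand{\ps}[1]{[\![#1^{1/p^\infty}]\!]}

\title{On function field Lang-Vojta: big local systems and the stabilizer theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

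\begin{document}
\maketitle

\begin{abstract}
We prove an analogue of function field Mordell-Lang in characteristic $p$, where the semiabelian variety is replaced by an $\ell$-adic local system with simple monodromy, and the group of finite rank by an isogeny class. It follows that if the points of bounded conductor over a global function field are Zariski dense, then either the local system comes from a curve, or its adjoint Frobenius slopes are at most $1$, as on a Shimura variety. Both alternatives occur. In particular, smooth hypersurfaces of bounded conductor, of dimension $\geq 2$ and of degree $\geq 3$ prime to $p$, are not dense in their parameter space, except possibly in six classical families.
\end{abstract}

\noindent 2020 Mathematics Subject Classification 14G05, 14F30 (primary), 11G35, 03C98 (secondary).

\section{Introduction}

Function field Mordell-Lang was proved in positive characteristic by Hrushovski \cite{Hr}, after work of Abramovich and Voloch \cite{AV}. In that proof, and in the later account by Benoist, Bouscaren and Pillay \cite{BBP}, a dense set of points is replaced by a generic type, which is studied through its stabilizer. The theorem controls integral points on subvarieties of semiabelian varieties. The Lang-Vojta conjecture asks for such control on all varieties of log general type, and the next class to consider consists of the varieties carrying a large semisimple local system, such as moduli spaces. Over $\mathbb C$ their hyperbolicity is known, see \cite{Bru}. Over $\Q$, Lawrence and Venkatesh \cite{LV} proved that integral points are not dense under a numerical condition on Hodge numbers. In characteristic $p$ the results known to us concern curves \cite{Sam}, varieties with ample cotangent bundle \cite{GR}, and Shimura varieties, where Bakker, Shankar and Tsimerman \cite{BST} obtain finiteness up to $p$-power isogeny (see also \cite{Pos}). Here we treat the local systems whose slopes are too large to occur on a Shimura variety.

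Throughout, $k=\overline{\F}_p$, $Y$ is a smooth geometrically connected variety over $\F_q$, and $V$ is a lisse $\overline\Q_\ell$-sheaf on $Y$ with {\em simple monodromy}: the Lie algebra of its geometric monodromy group is simple. This Lie algebra defines a lisse sheaf $\g\subset\End(V)$, whose Frobenius eigenvalues are algebraic numbers.

-- The {\em level} of $V$ is the supremum of the slopes $v(\alpha)/v(\#\F_q(y))$, where $y$ is a closed point, $\alpha$ an eigenvalue of Frobenius on $\g_y$, and $v$ a $p$-adic valuation. So one closed point suffices to certify that the level is $>1$.

-- $V$ is {\em big} if it has infinite monodromy on every irreducible $X\subset Y_\kappa$ of positive dimension which has dense image in $Y$, for every algebraically closed field $\kappa\supset k$. Monodromy on $X$ is computed on the smooth locus.

-- $V$ {\em comes from a curve} if, on some variety generically finite and dominant over $Y$, the sheaf $\g$ is the pullback of a lisse sheaf on a curve.

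-- Let $K$ be a finitely generated extension of $k$. A point $y\in Y(\overline K)$ gives a representation $y^*V$ of an open subgroup of $\Aut(\overline K/K)$. Two points are {\em isogenous} if the semisimplifications of their representations agree on an open subgroup. Isogeny classes are stable under the Frobenius of $Y$.

\medskip
We prove the following.

(i) (Theorem \ref{ML}.) If $V$ is big and of level $>1$, then outside a proper closed subset of $Y$, the nonconstant points of an isogeny class form finitely many Frobenius orbits. There is no restriction on their separable or inseparable degrees over $K$.

(ii) (Theorem \ref{LV}.) If $V$ has level $>1$ and does not come from a curve, then the points of $Y$ over a global function field at which $V$ has bounded conductor lie in a proper closed subset of $Y$. This gives the non-density predicted by Lang and Vojta for rational points on projective varieties, constant or not, and for integral points when $V$ is tame (Corollary \ref{BL}).

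(iii) (Theorem \ref{hyp}.) The analogue of the theorem of Lawrence and Venkatesh holds for hypersurfaces of every dimension $n\geq2$ and every degree $d\geq 3$ prime to $p$, apart from six pairs $(n,d)$. The theorem over $\Q$ in \cite{LV} requires $n$ to be large, and $d$ to be large in terms of $n$.

\medskip
In (i) and (ii) we assume no ordinarity, no liftability and no geometric origin. Both statements fail in level $1$ (Section \ref{sharp}), and we prove nothing about level $\leq1$, which is the case of families of abelian varieties. Our exceptional subsets are not effective.

To two infinitesimally close generic points of $Y$ we attach a period, which lies in a graded unipotent group. As in \cite{AV}, compactness turns a dense isogeny class into a period which does not depend on the base point. The {\em stabilizer theorem} says that such a period is trivial. Otherwise, commutators and rescaling by Frobenius produce one in the centre of the group, whose weight is the largest slope. But the identity $(\gamma-1)^{p^n}=\gamma^{p^n}-1$, applied to the corresponding motion $\gamma$ of the generic point, bounds this weight by $1$.

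Several ingredients have precedents. The combination of a period map with a finiteness theorem for Galois representations is the strategy of \cite{LV}. For $p$-divisible groups our unipotent group is that of Caraiani and Scholze \cite{CS}. The use of large Frobenius powers to separate variables comes from Chai's rigidity theorem \cite{Chai} and its extensions by Chai and Oort. Proposition \ref{mono}(ii) is a variant of the local monodromy theorem of D'Addezio and van Hoften \cite{DvH}. The bound on the weight is related to the theorem of Drinfeld and Kedlaya on gaps between slopes \cite{DK}, and its proof recovers finite level from a H\"older estimate, as in \cite{BR}. The deep results we quote are the existence of crystalline companions and D'Addezio's parabolicity theorem.

Section 2 constructs the periods. Section 3 proves the stabilizer theorem, together with the injectivity of the period map at generic points. Section 4 contains the diophantine theorems and Section 5 the examples. The appendix reduces a general $V$ to a big one. We use the basic theory of $F$-isocrystals freely, for which see \cite{Notes}.

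\section{Periods}

\subsection{Preliminaries}\label{prelim}

\begin{fact}\label{comp} Let $S$ be a smooth geometrically connected variety over a finite field.

(i) {\rm (\cite{Laf}, \cite{Abe}, \cite[Theorem 0.1.1]{Ked})} An irreducible lisse sheaf on $S$ with determinant of finite order has algebraic Frobenius eigenvalues and is pure of weight $0$. For each embedding $\overline\Q\subset\overline\Q_p$ it has a companion, that is, an irreducible overconvergent $F$-isocrystal with the same Frobenius polynomials.

(ii) {\rm (\cite{DA1})} For semisimple companions, the identity components of the arithmetic monodromy groups, with their tautological representations, are isomorphic over a common algebraically closed field. The monodromy group of the isocrystal underlying an overconvergent $F$-isocrystal is normal in the arithmetic one, with commutative quotient.

(iii) {\rm (\cite{Abe}, \cite{AC})} The Frobenius polynomials determine an overconvergent $F$-isocrystal up to semisimplification. If it is pure, its underlying isocrystal is semisimple.

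(iv) {\rm (\cite{Laf}, \cite[Theorem 1.1]{EK})} If $S$ is a curve, it carries finitely many irreducible lisse sheaves of given rank and bounded conductor, up to twist by constant characters.
\end{fact}

By (iii) and Dieudonn\'e-Manin, a pure overconvergent $F$-isocrystal becomes isomorphic to its semisimplification over $k$. The reference \cite{Ked} is needed only when $\dim S>1$ and no companion is supplied by crystalline cohomology.

\begin{fact}[{\cite[Theorem 1.1.1]{DA2}}]\label{para} For an overconvergent $F$-isocrystal with constant slopes on a smooth geometrically connected variety over a perfect field, the monodromy group of the underlying convergent isocrystal is the stabilizer of the slope filtration in the monodromy group of the underlying overconvergent isocrystal.
\end{fact}

We use this for semisimple objects with coefficients in a finite extension of $\Q_p$. That case follows by forgetting the coefficients and projecting.

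\begin{fact}[{Pink, \cite[8.18.2]{ESDE}}]\label{pink} Let $S\to T$ be a smooth morphism of smooth connected varieties with geometrically connected fibres. For a lisse sheaf on $S$, the geometric monodromy group on the fibres over a dense open subset of $T$ is conjugate to that on the generic fibre.
\end{fact}

Until the end of Section 3, {\em $V$ is big and of level $>1$}. Let $\E$ be the companion of $\g$ for an embedding which gives some slope $>1$. By Grothendieck's specialization theorem, the largest generic slope of $\E$ is $>1$. Hence each of the two hypotheses is preserved by dominant generically finite maps. Passing to a finite \'etale cover of an open subset and enlarging $q=p^m$, we arrange the following.

-- $Y=\mathrm{Spec}\,A$, with \'etale coordinates $t_1,\dots,t_d\in A$.

-- The monodromy group of $\E$ is a connected simple adjoint group acting on its Lie algebra (Fact \ref{comp}(ii)). So $\E$ has a Lie bracket. It has coefficients in a totally ramified finite extension $E$ of $\Q_q=W(\F_q)[1/p]$.

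-- The slopes of $\E$ are constant and lie in $\frac1m\Z$.

\smallskip
Put $L=k(Y)$ and $\Qb=W(k)[1/p]$. Let $\Omega$ be an algebraic closure of $L$, and $\tilde A\subset\Omega$ the perfection of the union of the finite \'etale $A$-subalgebras of $\Omega$. Let $\mathcal A\subset W(\tilde A)$ be the complete lift of $A$ with coordinates $[t_i]$. Then $\E$ is a finite projective $\mathcal A[1/p]$-module $M$ with a connection $\nabla$ and a $q$-Frobenius $\Phi$. The slope filtration splits over the perfect ring $\tilde A$ \cite{Katz}, and its graded pieces, which are twists of unit-root objects, become constant there \cite{Crew}. So if we put
\[N_\lambda=\{a\in M\otimes_{\mathcal A} W(\tilde A):\Phi a=q^{-\lambda}a\},\qquad N=\bigoplus_\lambda N_\lambda,\]
then
\begin{equation}\label{triv} N\otimes_{\Q_q}W(\tilde A)[1/p]=M\otimes_{\mathcal A}W(\tilde A).\end{equation}
Tensor products with $N$ are taken over $\Q_q$. We call $\lambda$ the {\em weight}. The space $N$ is a graded absolutely simple Lie algebra over $E$, and $\Aut(\Omega/\F_q(Y))$ acts continuously on it by graded automorphisms $\rho(\sigma)$. We fix a homogeneous basis of a $\rho$-stable lattice.

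Let $\uu=\bigoplus_{\lambda>0}N_\lambda$. The weights are symmetric, so the largest one, $\lambda_{\max}$, is $>1$. {\em The centre of $\uu$ lies in weight $\lambda_{\max}$.} Indeed, a highest weight vector for $N_0$ in this centre is killed by all positive root vectors of $N$, so it is a highest root vector.

\subsection{Pairs}

By a {\em valued field} we mean a perfect field $C\supset k$, complete for a nontrivial real valuation $v$, with valuation ring $\OO_C$. We enlarge $C$ whenever convenient. By amalgamation, an isometry between subfields of $C$ extends to an isometric automorphism of a larger valued field. An element fixed by all such automorphisms over a valued subfield $C_0$ belongs to $C_0$. This is Ax's theorem \cite{Ax} for elements of the completed algebraic closure of $C_0$, and any other element is conjugate to all elements close enough to it.

Fix a nonprincipal ultrafilter on $\mathbb N$. The {\em ultraproduct} of valued fields $C_n$ consists of the sequences with $\lim v(a_n)>-\infty$, modulo those with $\lim v(a_n)=+\infty$. It is a valued field. For a perfect field $F$ we write $F\ls\eps$ for the $\eps$-adic completion of $F(\eps^{1/p^\infty})$.

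\begin{definition} A {\em pair} on a field $F\supset k$ consists of two $k$-embeddings $x,y:F\to\OO_C$ which are congruent modulo the maximal ideal (written $x\equiv y$). It is a {\em $\kappa$-pair} if they agree on the subfield $\kappa$.
\end{definition}

We will use three elementary facts, of which the first two come from Hensel's lemma.

(P1) For $0<r\leq\infty$, the elements $a$ with $v(xa-ya)\geq r$ form a subfield which is separably closed in $F$. If $C$ is algebraically closed, a pair on $F$ extends to $\overline F$.

(P2) Let $\kappa\subset F$ be algebraically closed fields, and $(s_i)$ a transcendence basis of $F/\kappa$. Given $x$ and elements $s_i'\equiv x(s_i)$ of $\OO_C$, there is a unique $\kappa$-pair $(x,y)$ with $y(s_i)=s_i'$.

(P3) Suppose moreover that $C_0\supset x(\kappa)$ is a valued subfield, whose residue field is algebraically independent over $\kappa$ from the reduction of $x(F)$. Then $x$ maps any $\kappa$-basis of $F$ to a family which is orthonormal over $C_0$. This determines the valuation on $C_0\cdot x(F)$.

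\smallskip
For $s>0$ define a valuation on $W(\OO_C)[1/p]$ by
\[w_s\Big(\sum p^n[a_n]\Big)=\inf_n\,(n+s\,v(a_n)).\]
Let $B(C)$ be the completion for all the $w_s$. It is the ring $B^+$ of \cite{FF}, and it does not change if $v$ is multiplied by a constant. We put $w=w_1$, and extend $w_s$ to vectors and matrices by taking the minimum over the coordinates. Note that $w_s(f)$ is nondecreasing in $s$, and that the $q$-Frobenius $\varphi$ satisfies $w_s(\varphi f)=w_{qs}(f)$. On
\[B^\lambda(C)=\{f\in B(C):\varphi f=q^\lambda f\}\]
we therefore have $w_{qs}=w_s+m\lambda$. In particular $w(f)=\infty$ implies $f=0$ there.

\begin{lemma}\label{orth} If a family $(e_i)$ in $\OO_C$ is orthogonal over a valued subfield $C_0$, then $([e_i])$ is orthogonal over $B(C_0)$ for every $w_s$.
\end{lemma}

\begin{proof} The Witt addition polynomials are homogeneous, so
\[w_s([a+b]-[a]-[b])\geq1+s\min(v(a),v(b)).\]
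Take finitely many $f_i=\sum_np^n[a_{in}]$ over $C_0$, and let $\mu=\min_iw_s(f_i[e_i])$. Then $\sum_if_i[e_i]$ differs from $\sum_np^n[\sum_ia_{in}e_i]$ by an element with $w_s\geq\mu+1$, and the latter sum has $w_s=\mu$. Conclude by density.
\end{proof}

\subsection{The period of a pair}

Let $x:\tilde A\to\OO_C$ be a homomorphism of $\F_q$-algebras. It makes $B(C)$ an $\mathcal A$-algebra, and (\ref{triv}) gives an isomorphism $i_x$ from $N\otimes B(C)$ to $M_x=M\otimes_{\mathcal A}B(C)$. If $x\equiv y$, put
\[\delta(x,y)=\min_iv(xt_i-yt_i).\]
The Taylor isomorphism $T_{x,y}:M_y\to M_x$ is given by
\[T_{x,y}(a\otimes1)=\sum_\alpha\frac{\nabla^\alpha a}{\alpha!}\otimes([yt]-[xt])^\alpha .\]
The series converges because $w_s([yt_i]-[xt_i])\geq\min(1,s\delta(x,y))$, while the $p$-adic valuation of $\nabla^\alpha a/\alpha!$ is at least $-o(|\alpha|)$ for a convergent isocrystal. Taylor isomorphisms are transitive, and compatible with Frobenius, with morphisms of isocrystals and with pullback. We define the {\em period}
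\[c(x,y)=i_x^{-1}T_{x,y}\,i_y\in\Aut(N\otimes B(C)).\]
The period of a pair on a field containing $\Omega$ is that of its restriction to $\tilde A$. Periods are functorial in $C$, and
\begin{equation}\label{cocycle}c(x,z)=c(x,y)c(y,z),\qquad c(x\sigma,y\sigma)=\rho(\sigma)^{-1}c(x,y)\rho(\sigma).\end{equation}

Let $U(C)$ be the group of automorphisms $g=\exp(\mathrm{ad}\sum_{\lambda>0}g_\lambda)$ with $g_\lambda\in N_\lambda\otimes B^\lambda(C)$. We write $\log g=\sum g_\lambda$, so that $\log(hgh^{-1})=h(\log g)$. Convergence in $U(C)$ refers to $w$.

\begin{proposition}\label{limit} (i) $c(x,y)\in U(C)$.

(ii) Let $x_n\equiv y_n:\tilde A\to\OO_{C_n}$ satisfy $\delta(x_n,y_n)\geq r>0$. Then $w(c(x_n,y_n))$ is bounded below. The induced maps $x,y$ to the ultraproduct are congruent, and
\[w(c(x,y)-g)=\lim w(c(x_n,y_n)-g)\]
for $g=1$, and for any $g\in U(C_0)$ if $C_0$ is contained in all the $C_n$.
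\end{proposition}

\begin{proof} (i) The period commutes with $\Phi\otimes\varphi$, so the part of $c(x,y)-1$ which shifts weights by $\lambda$ has entries in $B^\lambda(C)$. Since $x\equiv y$, we have $w_s(W(x)a-W(y)a)\to\infty$ as $s\to\infty$ for all $a\in W(\tilde A)$. Hence $w_s(c(x,y)-1)\to\infty$, and the parts with $\lambda\leq0$ vanish. Finally the period respects the bracket, so its logarithm is a derivation, and derivations of $N$ are inner.

(ii) By Hensel's lemma, $v(x_na-y_na)\geq r$ for $a$ in a finite \'etale $A$-algebra. So $x\equiv y$. The Taylor series converges uniformly in $n$. Thus, up to an error with $w$ as large as we like, $c(x_n,y_n)-g$ and $c(x,y)-g$ are the images of one matrix over $W(\prod_n\OO_{C_n})[1/p]$. For such a matrix the assertions follow from the formula for $w$.
\end{proof}

Fix $\tau\in\Aut(\Omega/\F_q(Y))$ inducing the $q$-th power map on $k$. For a $k$-embedding $x$ of $\Omega$ and $a\in\Z$, define a $k$-embedding by $x^{[a]}(b)=x(\tau^{-a}b)^{q^a}$. Let $\mathsf F$ be the automorphism of $N$ equal to $q^\lambda\rho(\tau)$ on $N_\lambda$. By functoriality and (\ref{cocycle}),
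\begin{equation}\label{frob}\log c(x^{[a]},y^{[a]})=\mathsf F^a\log c(x,y).\end{equation}
For $g\in U(C)$ put $\delta(g)=\min_\lambda p^{\,w(g_\lambda)/\lambda}$. Twisting a pair by $[a]$ multiplies both $\delta(x,y)$ and $\delta(c(x,y))$ by $q^a$.

\subsection{Monodromy along subvarieties}

Bigness is used only in the next proposition.

\begin{proposition}\label{mono} Let $\Omega'\supset\Omega$ be an algebraically closed field of finite transcendence degree, and $\kappa\subset\Omega'$ an algebraically closed subfield which does not contain $\Omega$.

(i) $\Aut(\Omega'/\kappa L)$ fixes no nonzero vector of $\uu$.

(ii) There is a transcendence basis $s_1,\dots,s_e$ of $\Omega'/\kappa$ with the following property. Let $(\id,D_i)$ be the $\kappa$-pair with values in $\Omega'\ls\eta$ such that $D_is_i=s_i(1+\eta)$ and $D_is_j=s_j$ for $j\neq i$. Then a vector of $N\otimes\Qb$ fixed by all the $c(\id,D_i)$ commutes with $\uu$. In particular some $c(\id,D_i)$ is not $1$.
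\end{proposition}

\begin{proof} Choose a morphism $S\to T$ of affine varieties over a finite field, as in Fact \ref{pink}, such that $\Omega'$ and $\kappa$ are the algebraic closures of the function fields of $S$ and $T$. We can assume that $L\subset\Omega'$ comes from a dominant map $S\to Y$, and that there are units $s_1,\dots,s_e$ which are \'etale coordinates for $S/T$. As $V$ is big, it has infinite monodromy on the geometric generic fibre. This monodromy group is normalized by an open subgroup of $\pi_1(Y)$, so its Lie algebra is all of $\g$. By Fact \ref{pink} the same holds on some closed fibre $Z$.

Let $\tilde R\subset\Omega'$ and $\tilde R_Z$ be the analogues of $\tilde A$ for $S$ and $Z$. We have $\tilde A\subset\tilde R$, and we choose a map $\tilde R\to\tilde R_Z$ over the inclusion of $Z$. A $k$-point of $\tilde R_Z$ identifies $N\otimes\Qb$ with a fibre of $\E|_Z$. By Fact \ref{comp}(ii), the overconvergent isocrystal $\E|_Z$ has the full adjoint group as monodromy group. By Fact \ref{para}, the monodromy group $P$ of the convergent isocrystal $\E|_Z$ has Lie algebra $(N_0\oplus\uu)\otimes\Qb$.

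(i) The vectors of $N_\lambda$ fixed by $\pi_1(S_\kappa)$ form a representation of $\pi_1(S)$. A finite \'etale cover of $S$ which is trivial on $S_\kappa$ becomes trivial after a finite base change of $T$, so it is trivial on $Z_k$. Thus these vectors are fixed by $\pi_1(Z_k)$. They define a constant subobject of a graded piece of the slope filtration of $\E|_Z$, on which $P$ acts trivially. But $N_0$ contains the element defining the grading, which acts on this piece by $\lambda$. So there are no such nonzero vectors if $\lambda\ne0$.

(ii) Let $a\in N\otimes\Qb$ be fixed. The map $D_i$ sends $\tilde R$ into $\tilde R\ps\eta$, and it is compatible with $\tilde R\to\tilde R_Z$ because it is the identity on $T$. The Taylor series is defined over the same rings. So the equations $c(\id,D_i)a=a$ specialize to $Z$, and we now work there.

Let $\mathcal R\subset W(\tilde R_Z)$ be the complete lift of the universal \'etale cover of $Z$ with coordinates $[s_i]$, and $M_{\mathcal R}$ the module with connection given by $\E$ over $\mathcal R[1/p]$. The ring $W(\tilde R_Z)$ is the completed direct sum of the $\mathcal R[s]^r$ for $r\in(\Z[1/p]\cap[0,1))^e$. By (\ref{triv}) we can write $a=\sum_ra_r[s]^r$ with $a_r\in M_{\mathcal R}$. With $\pi=[1+\eta]-1$, our equation becomes
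\[\sum_r[s]^r\,[1+\eta]^{r_i}\,G_r(\pi)=\sum_r[s]^ra_r,\qquad G_r(\pi)=\sum_n\frac{[s_i]^n\nabla_i^na_r}{n!}\,\pi^n .\]
By Lemma \ref{orth}, applied to a $k$-basis of $\tilde R_Z$, multiplication is isometric on $W(\tilde R_Z)[1/p]\otimes_{\Qb}B(k\ls\eta)$. So we may compare the terms, and get $[1+\eta]^{r_i}G_r(\pi)=a_r$.

Each $G_r$ is a power series converging on the open unit disc. A nonzero series of this kind does not vanish at $\pi$, since its lowest term dominates for $w_s$ when $s$ is large. Suppose $a_r\neq0$. Applying a linear form and normalizing, we get such a scalar series $G$, with $G(0)=1$ and $G(\pi)=[1+\eta]^{-r_i}$. Raising to a power of $p$ shows that $G$ is the binomial series $(1+\pi)^{-r_i}$. This converges on the open unit disc only if $r_i\in\Z_p$, that is, $r_i=0$. As this holds for all $i$, we have $a=a_0$. Then $G_0(\pi)=a_0$ gives $\nabla a=0$.

The horizontal vectors of $M_{\mathcal R}$ which lie in $N\otimes\Qb$ form a subspace stable under $\Phi$ and $\pi_1(Z)$. So it has the form $\bigoplus\mathfrak z_\lambda\otimes\Qb$, for subrepresentations $\mathfrak z_\lambda\subset N_\lambda$. By Galois descent \cite{Crew}, $\mathfrak z_\lambda\otimes\mathcal R[1/p]$ comes from a subobject of $\E|_Z$. Therefore $P$ preserves $\mathfrak z_\lambda\otimes\Qb$. Since $\uu$ raises weights, $[\uu,\mathfrak z_\lambda]=0$.
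\end{proof}

\section{The stabilizer theorem}

For $0\leq j\leq d$, let $\kappa_j$ be the algebraic closure of $k(t_1,\dots,t_j)$ in $\Omega$. It is stable under $\tau$, so twists of $\kappa_j$-pairs are $\kappa_j$-pairs. Consider the statement
\[(I_j)\qquad\text{if $(x,y)$ is a $\kappa_j$-pair on $\Omega$ and $c(x,y)=1$, then $x=y$.}\]
It is trivial for $j=d$. In Sections \ref{trans} and \ref{stabsec} we fix $j$, put $\kappa=\kappa_j$, and {\em assume} $(I_j)$. In Section \ref{inj} we use the results to prove $(I_{j-1})$. Pairs are on $\Omega$ unless another field is named.

\subsection{Translations}\label{trans}

\begin{lemma}\label{holder} There is $0<c_0\leq1$ such that all $\kappa$-pairs satisfy
\[c_0\,\delta(x,y)\leq\delta(c(x,y))\leq c_0^{-1}\delta(x,y).\]
\end{lemma}

\begin{proof} We may assume $x\ne y$ and, after twisting, $1\leq\delta(x,y)<q$. The first inequality then follows from Proposition \ref{limit}(ii). If the second failed, there would be a sequence of such pairs with $w(c(x_n,y_n)-1)\to\infty$. Its ultraproduct would be a $\kappa$-pair with $\delta\leq q$ and trivial period, contrary to $(I_j)$.
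\end{proof}

\begin{definition} An embedding $x:\Omega\to\OO_C$ is {\em generic} over a valued subfield $C_0$ if the reductions of the $x(t_i)$ are algebraically independent over the residue field of $C_0$. An element $h\in U(C_0)$ is a {\em translation} over $C_0$ if it is the period of a $\kappa$-pair which is generic over $C_0$.
\end{definition}

Let $h$ be a translation over $C_0$. By (P3), all generic embeddings are conjugate over $C_0$. So for {\em every} generic $x$ there is a $\kappa$-pair $(x,y)$ with period $h$. By $(I_j)$ the embedding $y$ is unique, and we call it $xh$. By uniqueness it takes values in the closure of $C_0\cdot x(\Omega)$. It is again generic. Hence the translations over $C_0$ form a group, the stabilizer of the generic type.

\begin{lemma}\label{closed} Let $g_n\to g$ in $U(C)$, let $x:\Omega\to\OO_C$ be a $k$-embedding, and let $a_n\in\Z$ with $|a_n|\to\infty$. Suppose that $g_n$ is the period of a $\kappa$-pair $(x_n,y_n)$, in an extension of $C$, with $x_n\equiv x^{[a_n]}$. Then $g$ is a translation over $C$.
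\end{lemma}

\begin{proof} By Lemma \ref{holder}, $\delta(x_n,y_n)$ is bounded away from $0$. By Proposition \ref{limit}(ii) the ultraproduct is a $\kappa$-pair with period $g$. To see that it is generic over $C$, let $\xi$ be the reduction of $x(t)$, and $Q$ a nonzero polynomial over the residue field of $C$. We must show that $Q(\xi^{q^a})\neq0$ for large $|a|$.

Let $k_1$ be generated over $k$ by $\xi$ and the coefficients of $Q$. Since $\bigcap_ek_1^{q^e}=k$, a finite subset of $k_1$ which is linearly independent over $k$ remains so over $k_1^{q^e}$ for large $e$. For $a>0$, apply this to a $k$-basis of the span of the coefficients of $Q$, and use that $\xi^{q^a}$ is algebraically independent over $k$. For $a<0$, raise to the power $q^{-a}$ and apply it to the monomials in $\xi$ which occur.
\end{proof}

\subsection{The stabilizer is trivial}\label{stabsec}

\begin{theorem}\label{stab} The only translation is $1$.
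\end{theorem}

\begin{proof} Suppose not. Then $j<d$. Among all translations $h\neq1$, over all valued fields $C_0$, choose one for which the lowest weight $\lambda_0$ occurring in $\log h$ is as large as possible.

\medskip\noindent{\em Claim 1.} $h$ commutes with the period of every $\kappa$-pair generic over $C_0$.

\smallskip\noindent{\em Proof of Claim 1.} For such a period $u$, let $(h^{-1}u_\mu)_\nu$ be the component of weight $\nu$ of the vector $h^{-1}(u_\mu)$. Let $\theta$ be the least value of $\mu/\nu$ for which this is nonzero for some $u$. Then $0<\theta\leq1$. If $\theta=1$, then $h$ fixes every $\log u$, and we are done. So suppose that $\theta<1$, and that it is attained by $u=c(x,x')$, for a pair with values in $C\supset C_0$.

Let $a=n!$ with $n$ large. The embeddings $x^{[a]}$ and $x'^{[a]}$ are generic over $C_0$, so we can form the $\kappa$-pair $(x^{[a]}h,\,x'^{[a]}h)$. Its period is $h^{-1}c(x^{[a]},x'^{[a]})h$. Twist it by $[-\theta a]$. We obtain a $\kappa$-pair congruent to $x^{[(1-\theta)a]}$, whose period $g_n\in U(C)$ has logarithm $\mathsf F^{-\theta a}h^{-1}\mathsf F^a\log u$. In weight $\nu$ this is
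\[\sum_\mu q^{a(\mu-\theta\nu)}\,\rho(\tau)^{-\theta a}\big(h^{-1}\rho(\tau)^au_\mu\big)_\nu .\]
The terms with $\mu<\theta\nu$ vanish, by the definition of $\theta$ applied to $(x^{[a]},x'^{[a]})$. Those with $\mu>\theta\nu$ tend to $0$. As $\rho(\tau)$ lies in a profinite group, $\rho(\tau)^a$ and $\rho(\tau)^{\theta a}$ tend to $1$. So $g_n\to g$, where
\[\log g=\sum_\nu(h^{-1}u_{\theta\nu})_\nu\neq0.\]
By Lemma \ref{closed}, $g$ is a translation over $C$. But $h^{-1}-1$ raises weights by at least $\lambda_0$, so every weight $\nu$ of $\log g$ satisfies $\nu\geq\theta\nu+\lambda_0>\lambda_0$. This contradicts the choice of $h$.

\medskip\noindent{\em Claim 2.} $\log h$ is homogeneous of weight $\lambda_{\max}$.

\smallskip\noindent{\em Proof of Claim 2.} Embed $C_0$ and $\Omega\ls\eta$ in a valued field, using a Gauss valuation, so that the elements $b\eta^r$ are orthogonal over $C_0$ as $b$ runs over a $k$-basis of $\Omega$. The elements $[b\eta^r]$, $r\ge0$, span a dense $\Qb$-subspace of $B(\Omega\ls\eta)$. So by Lemma \ref{orth} this ring is linearly disjoint from $B(C_0)$ over $\Qb$.

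Write $\log h=\sum a_l\otimes f_l$, with $a_l\in\uu\otimes\Qb$ and with $f_l\in B(C_0)$ linearly independent over $\Qb$. The pairs $(\id,D_i)$ given by Proposition \ref{mono}(ii) for $\Omega'=\Omega$ are generic over $C_0$. By Claim 1 their periods fix $\log h$, hence they fix each $a_l$. So each $a_l$ is central in $\uu\otimes\Qb$, and has weight $\lambda_{\max}$.

\medskip
Now fix $x$ generic over $C_0$, and identify $\Omega$ with $x(\Omega)$. Let $C_1$ be the closure of $C_0\cdot\Omega$, and $F$ the closure of $C_0\cdot\kappa(t)^{sep}$. For a $\kappa$-pair $(x,x')$, let $\sigma$ be the isometric $C_0$-embedding of $C_1$ with $\sigma x=x'$. Then
\begin{equation}\label{lip}v(\sigma a-a)\geq v(a)+\delta(x,x')\qquad\text{for all }a\in F.\end{equation}
Indeed, this holds on $\kappa(t)^{sep}$ by (P1), on its $C_0$-span by (P3), and it passes to quotients and limits. Also by (P3), each $a\in C_1$ is uniquely a convergent sum $\sum_ra_rt^r$ with $a_r\in F$, and $v(a)=\min v(a_r)$. Here $t^r$ is a monomial in $t_{j+1},\dots,t_d$ with exponents in $\Z[1/p]\cap[0,1)$.

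\medskip\noindent{\em Claim 3.} There is $e$ such that $(xh^n)(t_l)\in F^{1/p^e}$ for all $n\geq0$ and all $l$.

\smallskip\noindent{\em Proof of Claim 3.} Write $a=(xh^n)(t_l)=\sum a_rt^r$. Fix $i>j$ and $\eta\ne0$ in the maximal ideal of $\OO_{C_0}$. Let $(x,x')$ be the $\kappa$-pair which multiplies $t_i$ by $1+\eta$ and fixes the other coordinates. By uniqueness $\sigma(xh^n)=x'h^n$. By Claim 1, $(xh^n,x'h^n)$ has the same period as $(x,x')$. So Lemma \ref{holder} gives $v(\sigma a-a)\geq c_0^2v(\eta)$. On the other hand,
\[\sigma a-a=\sum_r(\sigma a_r-a_r)(1+\eta)^{r_i}t^r+\sum_ra_r\big((1+\eta)^{r_i}-1\big)t^r .\]
The first sum has valuation $\geq v(\eta)$ by (\ref{lip}). The second has coefficients in $F$. Hence, if $r_i\neq0$ has denominator $p^f$,
\[v(a_r)+p^{-f}v(\eta)\geq c_0^2\,v(\eta).\]
Letting $v(\eta)\to\infty$, we see that $a_r=0$ or $p^f\leq c_0^{-2}$. This proves the claim.

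\medskip
Let $\gamma:C_1\to C_1$ be the isometric $C_0$-embedding with $\gamma x=xh$, so that $\gamma^nx=xh^n$. By (\ref{lip}), the operator $\gamma-1$ raises the valuation of an element of $F^{1/p^e}$ by at least $p^{-e}\delta(x,xh)$. By Claim 3, all the elements $(\gamma-1)^nt_l$ lie in $F^{1/p^e}$. Since $(\gamma-1)^{p^n}=\gamma^{p^n}-1$, we get
\[\delta(x,xh^{p^n})\geq p^{\,n-e}\,\delta(x,xh).\]
But Lemma \ref{holder} and Claim 2 give
\[\delta(x,xh^{p^n})\leq c_0^{-1}\delta(h^{p^n})=c_0^{-1}p^{\,n/\lambda_{\max}}\,\delta(h).\]
As $\lambda_{\max}>1$, these are incompatible for large $n$.
\end{proof}

\begin{corollary}\label{const} Let $\Omega'\supset\Omega$ be algebraically closed of finite transcendence degree. Let $\kappa'\subset\Omega'$ be an algebraically closed subfield containing $\kappa$ but not $\Omega$. Let $(x,y)$ be a pair on $\Omega'$, and $C_0$ a valued subfield containing $x(\kappa')$ and $y(\kappa')$, whose residue field is the reduction of $x(\kappa')$. If $c(x,y)\in U(C_0)$, then $c(x,y)=1$.
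\end{corollary}

\begin{proof} Suppose $g=c(x,y)\neq1$. By Proposition \ref{mono}(i) there is $\sigma\in\Aut(\Omega'/\kappa'L)$ such that $g'=\rho(\sigma)^{-1}g\rho(\sigma)$ differs from $g$. By (P3), after enlarging $C$, there are isometric automorphisms $\alpha,\beta$ of $C$ over $C_0$ with $\alpha x=x\sigma$ and $\beta y=y\sigma$. Put $\gamma=\beta^{-1}\alpha$. The pair $(x\sigma,y\sigma)$ has period $g'\in U(C_0)$. Applying $\beta^{-1}$, we see that $(\gamma x,y)$ is a pair with period $g'$. So $(x,\gamma x)$ is a $\kappa'$-pair with period $h=gg'^{-1}\neq1$. Since $\gamma$ fixes $h$, we have $c(x,\gamma^bx)=h^b$ for all $b\ge0$.

Restrict to $\Omega$, and let $\mu$ be the highest weight occurring in $\log h$. Take $a=n!$ and $b=q^{\mu a}$, and twist $(x,\gamma^bx)$ by $[-a]$. The logarithm of the resulting period is $q^{\mu a}\mathsf F^{-a}\log h$, which tends to $h_\mu\neq0$. Lemma \ref{closed} gives a nontrivial translation, contrary to Theorem \ref{stab}.
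\end{proof}

\subsection{Injectivity of the period map}\label{inj}

\begin{theorem}\label{injective} $(I_j)$ holds for all $j$. In particular, a pair on $\Omega$ with trivial period is trivial, and Corollary \ref{const} holds with $\kappa=k$.
\end{theorem}

\begin{proof} Assume $(I_j)$ with $j\geq1$. Suppose that $(x,y)$ is a $\kappa_{j-1}$-pair with $x\neq y$ and $c(x,y)=1$. By $(I_j)$, the element $\eps=y(t_j)-x(t_j)$ is nonzero. Identify $\Omega$ with $x(\Omega)$, so that $\Omega\ls\eps\subset C$. If $\gamma$ is an isometric automorphism over this subfield, then $(y,\gamma y)$ is a $\kappa_j$-pair with trivial period, so $\gamma y=y$. Hence $y$ is an embedding
\[\Delta:\Omega\to\Omega\ps\eps,\qquad c(\id,\Delta)=1,\qquad\Delta t_j=t_j+\eps .\]
Let $\Omega'$ be an algebraic closure of the field $\Omega(\eps)\cdot\Delta(\Omega)$, and $\kappa'$ the algebraic closure of $\Omega(\eps)$ in it. Note that $\Delta(\kappa_j)\subset\kappa'$. {\em Periods of pairs on $\Omega'$ will be computed through the embedding $\Delta$.}

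Let $C_n$ be the completion of $\Omega(\eta^{1/p^\infty},\eps^{1/p^\infty})$ for the monomial valuation with $v(\eta)=1$ and $v(\eps)=1/n$. For a $k$-embedding $z:\Omega\to\Omega\ps\eta$ and for $\zeta\in\{\eps,\eps(1+\eta)\}$, the map
\[z_\zeta:\ \sum a_r\eps^r\mapsto\sum z(a_r)\zeta^r\]
embeds $\Omega\ls\eps$ in $C_n$, and divides the $\eps$-adic valuation by $n$. By functoriality,
\begin{equation}\label{leaf}c(z,z_\zeta\Delta)=1\quad\text{in }U(C_n).\end{equation}
Let $C_\infty$ be the completed algebraic closure of the ultraproduct of the $C_n$. There $\eps$ is a unit, and $z_\zeta$ embeds the whole field $\Omega\ls\eps$ in $\OO_{C_\infty}$.

\smallskip\noindent{\em Case 1: $\Delta(\Omega)\not\subset\kappa'$.} Then $j<d$. By Proposition \ref{mono}(ii) there is a $\kappa_j$-pair $(\id,D)$ with values in $\Omega\ls\eta$ and period $u\neq1$. By (\ref{leaf}), $(\id_\eps\Delta,D_\eps\Delta)$ is a $\kappa_j$-pair with period $u$ in each $C_n$. By Lemma \ref{holder} its $\delta$ is bounded away from $0$, independently of $n$. So it remains a pair with period $u$ in $C_\infty$.

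Thus in $C_\infty$ the maps $\id_\eps$ and $D_\eps$ are congruent on $\Omega$, on $\eps$ and on $\Delta(\Omega)$. They give a pair on $\Omega'$ with period $u$. Let $C_0$ be the completed algebraic closure of $\Omega(\eps,\eta)$ in $C_\infty$. It contains $\Omega\ls\eta$ and both images of $\kappa'$, and its residue field is $\kappa'$. Corollary \ref{const} gives $u=1$, a contradiction.

\smallskip\noindent{\em Case 2: $\Delta(\Omega)\subset\kappa'$.} The perfect closure of $\Omega(\!(\eps)\!)$ is henselian and perfect, hence algebraically closed in its completion. So the $\Delta t_i$ lie in $\Omega[\![\eps^{1/p^e}]\!]$ for some $e$. In each $C_n$, the pair $(\id_\eps\Delta,\id_{\eps(1+\eta)}\Delta)$ therefore has $\delta\geq p^{-e}$, and its period is $1$ by (\ref{leaf}). As before, $\id_\eps$ and $\id_{\eps(1+\eta)}$ give a pair on $\Omega'$ with values in $C_\infty$, now with period $1$.

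This pair is nontrivial, since it moves $\eps$. Its two members agree on the coefficient field $\Omega$, which does not contain $\Delta(\Omega)$, and over which $\Omega'$ has transcendence degree $1$. Apply Proposition \ref{mono}(ii) to this subfield. By (P2), our pair is the image of $(\id,D_1)$ under a continuous embedding of $\Omega'\ls\eta$. So $c(\id,D_1)=1$, a contradiction.
\end{proof}

\section{Mordell-Lang and Lang-Vojta}

\subsection{Isogeny classes}

\begin{theorem}\label{ML} Suppose that $V$ is big and of level $>1$. Let $K$ be a finitely generated extension of $k$, and $\Sigma\subset Y(\overline K)$ an isogeny class. There is a proper closed subset $Z\subset Y$ such that the points of $\Sigma$ outside $Z(\overline K)\cup Y(k)$ form finitely many Frobenius orbits.
\end{theorem}

\begin{proof} The semisimplification of $y^*\g$ is a direct summand of that of $\End(y^*V)$. So $\Sigma$ lies in finitely many isogeny classes for $\g$, and we may assume $V=\g$. Shrinking $Y$, passing to a finite \'etale cover and enlarging $q$ do not affect the statement, so we are in the setting of Section \ref{prelim}.

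Suppose the theorem false. As $Y$ has countably many closed subsets, there are nonconstant $y_n\in\Sigma$, in distinct Frobenius orbits, such that each proper closed subset contains only finitely many of them.

Let $b_1,\dots,b_r$ be a transcendence basis of $K/k$. Let $C_0$ be the completed algebraic closure of $\overline K(\eps_1,\dots,\eps_r)$, for a valuation which is trivial on $\overline K$ and takes positive, $\Q$-linearly independent values on the $\eps_i$. Its residue field is $\overline K$. Let $(x,x')$ be the pair on $\overline K$ where $x$ is the inclusion and $x'b_i=b_i+\eps_i$. The images of $x$ and $x'$ are algebraically independent over $k$, so $xa\neq x'a$ for $a\notin k$. Therefore $0<\delta(xy_n,x'y_n)<\infty$. Moving each $y_n$ in its Frobenius orbit, we arrange that
\begin{equation}\label{normal}1\leq\delta(xy_n,x'y_n)<q.\end{equation}
Extend $y_n$ to a $k$-homomorphism $\tilde A\to\overline K$, and put $g_n=c(xy_n,x'y_n)\in U(C_0)$.

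\medskip\noindent{\em Claim.} A subsequence of $(g_n)$ converges in $U(C_0)$.

\smallskip\noindent{\em Proof of the Claim.} Spread $y_1$ out to a morphism $S\to Y$ over a finite field, with $\overline{k(S)}=\overline K$. Replacing $S$ by a cover, we may assume that the semisimplification of $y_1^*\g$ is $\bigoplus W_i\otimes\chi_i$, where the $\chi_i$ are constant characters, and the $W_i$ have finite determinant and remain geometrically irreducible on every generically finite cover. On a suitable such cover $S_n$, the point $y_n$ is defined, and the semisimplification of $y_n^*\g$ is $\bigoplus W_i\otimes\chi_{i,n}$ with $\chi_{i,n}$ constant. Let $\mathcal W_i$ be the companion of $W_i$. By Fact \ref{comp}(iii),
\[y_n^*\E\simeq\bigoplus\mathcal W_i\otimes\chi_{i,n}\]
over $(S_n)_k$, with coefficients in $\overline\Q_p$. Over $k$, a constant $F$-isocrystal of rank one is determined by its slope. The slopes of the $\chi_{i,n}$ lie in a finite set, because $y_n^*\E$ has the same slopes as $\E$. So after passing to a subsequence and renumbering, each $y_n^*\E$ becomes isomorphic to $y_1^*\E$ on a cover, with coefficients in a finite extension $E_n$ of $E$.

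Such an isomorphism respects Taylor isomorphisms. By (\ref{triv}), $N_\lambda$ is the space where $\Phi=q^{-\lambda}$ in the fibre of $y_n^*\E$ over $\overline K$. So $g_n$ is conjugate to $g_1$ by an element of $GL(N\otimes_EE_n)$. Hence the matrix entries of all the $g_n$ lie in the $\Q_q$-span of those of $g_1$. This space is finite dimensional, and the $g_n$ are bounded by (\ref{normal}) and Proposition \ref{limit}(ii). The claim follows by compactness.

\medskip
So assume that $g_n\to g\in U(C_0)$. Let $K^*$ be the ultrapower of the field $\overline K$. The sequence $(y_n)$ defines a map $\tilde A\to K^*$. It is injective on $A$, hence on $\tilde A$, and we extend it to an inclusion $\Omega\subset K^*$. As the $y_n$ are distinct, $\Omega\not\subset\overline K$. Let $\Omega'$ be the algebraic closure of $\Omega\cdot\overline K$ in $K^*$.

The maps $x,x'$ induce embeddings of $K^*$ into the valuation ring of the ultrapower of $C_0$. They are congruent on the $b_i$, and on the $t_i$ by (\ref{normal}). By (P1) and \L o\'s's theorem they are congruent on the separable closure of $k(b,t)$, and hence on $\Omega'$. By Proposition \ref{limit}(ii) this pair has period $g\in U(C_0)$. Corollary \ref{const}, with $\kappa'=\overline K$, gives $g=1$. By Theorem \ref{injective} the two embeddings agree on $\Omega$. This contradicts the upper bound in (\ref{normal}).
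\end{proof}

The case $K=k(Y)$ is an analogue of Margulis's theorem that only arithmetic lattices have large commensurators.

\begin{corollary} Let $V$ be big and of level $>1$. Up to Frobenius on one factor, there are finitely many irreducible subvarieties of $Y_k\times Y_k$, generically finite and dominant over both factors, on which the two pullbacks of $V$ are generically isomorphic.
\end{corollary}

\begin{proof} Each gives a point isogenous to the tautological point of $Y(K)$, and lying in no proper closed subset of $Y$.
\end{proof}

\subsection{Rational and integral points}

\begin{theorem}\label{LV} Suppose that $V$ has level $>1$ and does not come from a curve. Let $K\supset\F_q$ be a global function field, and let $c\geq0$. There is a proper closed subset $Z\subset Y$ such that $Z(K)$ contains every $y\in Y(K)$ for which the Artin conductor of $y^*V$ has degree at most $c$.
\end{theorem}

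\begin{proof} There are finitely many effective divisors of degree $\leq c$. So by Fact \ref{comp}(iv) these points lie in finitely many isogeny classes over $Kk$ for $V$, and hence also for $\g$.

Take $Y'\to Y$, $f:Y'\to T$ and $\g'$ as in Proposition \ref{shaf}. Then $\g'$ is big and of level $>1$, and $\dim T\geq2$. Shrinking $Y$, we may assume that $Y'\to Y$ is finite and flat. Each of our points $y$ lifts to a point $y'$ of bounded degree over $K$, and the points $f(y')$ lie in finitely many isogeny classes for $\g'$. The constant ones are finite in number, since their degrees are bounded. By Theorem \ref{ML}, the others lie in the union of a proper closed subset of $T$ and finitely many Frobenius orbits. Each such orbit lies on a curve of $T$. So all the $f(y')$ lie in a proper closed subset of $T$, and its preimage in $Y'$ does not dominate $Y$.
\end{proof}

The subset $Z$ is defined over $\F_q$. So the theorem applies to a nonconstant variety over $K$, by taking for $Y$ the total space of a model.

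\begin{corollary}\label{BL} Suppose that $V$ has level $>1$ and does not come from a curve. Let $S$ be a smooth curve over $\F_q$, with function field $K$.

(i) If $V$ is tame on every curve mapping to $Y$, then the union of the images of the $\F_q$-morphisms $S\to Y$ is not dense in $Y$. In particular, for any dominant morphism $Y\to S$, the integral points are not dense in the generic fibre.

(ii) If there is a smooth projective morphism $Y\to S$ with generic fibre $X$, then $X(K)$ is not Zariski dense in $X$.
\end{corollary}

\begin{proof} In both cases the representations $y^*V$ are unramified on $S$, and it suffices to bound their Swan conductors at the finitely many other places $v$. In (i) these vanish. In (ii) they depend only on the fibre at $y\in X(K_v)$ of the finite \'etale Galois cover trivializing a reduction of $V$ modulo $\ell$. This fibre is locally constant on $X(K_v)$ by Krasner's lemma, and $X(K_v)$ is compact.
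\end{proof}

\section{Some examples}

\subsection{Hypersurfaces}

\begin{theorem}\label{hyp} Let $n\geq2$ and $d\geq3$, with $d$ prime to $p$ and
\[(n,d)\notin\{(2,3),(2,4),(3,3),(3,4),(4,3),(5,3)\}.\]
Let $K$ be a global function field of characteristic $p$, and let $c\geq0$. Consider the forms of degree $d$ over $K$ which define smooth hypersurfaces in $\mathbb P^{n+1}$ whose $\ell$-adic cohomology has conductor of degree at most $c$. Their coefficients satisfy a common nonzero polynomial over $\F_p$.

If $p>r+1$, where $r$ is the primitive Betti number, the same holds for all forms with $S$-integral coefficients and $S$-unit discriminant, for any finite set $S$ of places.
\end{theorem}

\begin{proof} Let $Y$ be the space of nonsingular forms and $V$ the primitive cohomology. Its geometric monodromy group is $Sp_r$ for odd $n$ and $O_r$ for even $n$ \cite[11.4.9]{KS}. So $\g$ is $(\mathrm{Sym}^2V)(n)$ or $(\Lambda^2V)(n)$. We check the hypotheses of Theorem \ref{LV}.

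Let $R$ be the Jacobian ring of a form defining a smooth hypersurface $X$. As $p\nmid d$, the partial derivatives give an exact sequence on $\mathbb P^{n+1}$
\[0\to T(-\log X)\to\OO(1)^{n+2}\to\OO(d)\to0 .\]
Its exterior powers and the residue map yield Griffiths's description, as in characteristic $0$. The primitive part of $H^j(X,\Omega_X^{n-j})$ is $R_{(j+1)d-n-2}$, and cup product with Kodaira-Spencer classes is multiplication by $R_d$. This cup product is the graded Gauss-Manin connection \cite[1.4.1.7]{Katz72}.

{\em The level.} The generic hypersurface is ordinary \cite{Ill}, so its slopes are given by its Hodge numbers. They run from $a$ to $n-a$, where $a=\lfloor(n+1)/d\rfloor$, and the extreme ones have multiplicity one exactly when $d\mid n+2$. So the largest slope of $\g$ is $n-2a-1$ if $n$ is even and $d\mid n+2$, and is $n-2a$ otherwise. This exceeds $1$ except for the six pairs listed.

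{\em $V$ does not come from a curve.} Otherwise there would be smooth locally closed divisors $Z$ of the ordinary locus, defined over finite fields and with dense union, on which $V$ has finite geometric monodromy. Crystalline cohomology gives an overconvergent $F$-isocrystal on $Y$ \cite{Ber}, with the same Frobenius polynomials as $V$ \cite{KM}. By Fact \ref{comp}(iii) it is constant on a finite \'etale cover of $Z_k$, so its slope decomposition there is horizontal. At ordinary points the slope decomposition is integral, and it reduces modulo $p$ to a splitting of the Hodge filtration (\cite{Katz}, \cite{Maz}). Thus the Hodge filtration is horizontal along each $Z$, and the map
\[R_d\to\mathrm{Hom}(R_b,R_{b+d}),\qquad b=(a+1)d-n-2,\]
has rank $\leq1$ at the generic point. But $R_b$ and $R_{b+d}$ are nonzero, so this map is injective by Macaulay duality, and $\dim R_d\geq2$. This is a contradiction.

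For the last assertion, take for $\ell$ a primitive root modulo $p$. Then $GL_r(\F_\ell)$ has order prime to $p$, so $V$ is tame and Corollary \ref{BL}(i) applies.
\end{proof}

\subsection{The two alternatives}\label{sharp}

Neither hypothesis of Theorem \ref{LV} can be dropped. If $Y$ is a curve and $K=\F_q(Y)$, the tautological point lies in no proper closed subset. Its Frobenius twists all have the same conductor and are dense in $Y_K$.

For the level, let $Y$ be a component of a Hilbert modular surface modulo a split prime $p$, and $V$ a rank two factor of the $\ell$-adic Tate module. Then $V$ is big and has level $1$. A suitable power $F_1$ of a partial Frobenius preserves $Y$, and $F_1^*V\simeq V$. Let $y:S\to Y$ be a modular curve. The points $F_1^n\circ y$ are isogenous and have the same conductor. Their images are distinct curves, because $F_1$ multiplies the ratio of the degrees of the two Hodge line bundles by a nontrivial power of $p$. So Theorems \ref{ML} and \ref{LV} both fail in level $1$.

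\section{Appendix: reduction to a big local system}

The following is a form of the Shafarevich map of Campana and Koll\'ar \cite{Kol}. We include a proof in characteristic $p$.

\begin{proposition}\label{shaf} After enlarging $q$, there are smooth geometrically connected varieties $Y'$ and $T$, a dominant generically finite map $Y'\to Y$, a dominant map $f:Y'\to T$, and a big lisse sheaf $\g'$ on $T$ such that $f^*\g'\simeq\g|_{Y'}$. The sheaf $\g'$ has simple monodromy and is its own adjoint sheaf.
\end{proposition}

\begin{proof} The last sentence is automatic, since a dominant map has open image on fundamental groups. By induction it suffices, when $V$ is not big, to find such data with $\dim T<\dim Y$, without asking that $\g'$ be big.

Let $\xi$ be a generic point of $Y$ in a large algebraically closed field, and $\Omega=\overline{k(\xi)}$. Choose an algebraically closed field $\kappa$ of finite transcendence degree such that $\g$ has finite monodromy on the locus $X$ of $\xi$ over $\kappa$, with $\dim X>0$ as large as possible. Let $(\kappa',X')$ be a conjugate of $(\kappa,X)$ over $\Omega$, independent from it over $\Omega$. Let $b\subset\kappa'$ be a transcendence basis of $\kappa'\Omega$ over $\Omega$, and put $\kappa''=\overline{\kappa(b)}$. The locus of $\xi$ over $\kappa''$ is still $X$, and $X'$ is defined over a finite extension $F$ of $\kappa''(\xi)$.

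The smooth locus of $X'_F$ has the $F$-point $\xi$. So its fundamental group is the semidirect product of its geometric fundamental group and the Galois group of $F$. Both act on $\g$ through finite groups. Let $\xi'$ be a generic point of $X'$ over $\overline F$, and $X''$ its locus over $\kappa''$. As $F(\xi')$ is finitely generated over $\kappa''(\xi')$, the monodromy on $X''$ is finite. Now $X''$ contains $X'$, hence $\xi$, hence $X$. By maximality $X=X''=X'$. So $X$ is defined over $\kappa\cap\kappa'\subset\Omega$, and we may assume that $\kappa\subsetneq\Omega$.

Choose a finite extension $L'$ of $\F_q(Y)$ which contains a transcendence basis of $\kappa$, and whose Galois group has torsion-free image in $\Aut(\g)$. Then $\Aut(\Omega/L'\kappa)$ acts trivially, so the representation factors through the Galois group of $L'\cap\kappa$. After a purely inseparable extension, $L'$ is separable over $L'\cap\kappa$, and this extension comes from a smooth surjection $f:Y'\to T$. The representation is unramified on $T$, because $f$ has sections \'etale locally. It is the required $\g'$.
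\end{proof}

\end{document}
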